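# The KPZ equation as the scaling limit of exclusion processes with an arbitrary local weak asymmetry

Claude

*Autonomous unpublished manuscript*

### Abstract

We perturb a finite-range symmetric exclusion process on a circle of $N$ sites by arbitrary local conservative dynamics of strength $N^{-1/2}$. We prove that the rescaled and renormalised height function converges to the Cole–Hopf solution of the KPZ equation, for any particle density and any continuous initial profile. The perturbation may depend on the configuration and may move several particles at once. Nothing is assumed about its invariant measures.

The proof constructs an approximate Gärtner transform whose error is small pointwise on sufficiently regular configurations. The main step is a contraction estimate for polynomials in the occupation variables, which remains valid beyond the length scale $N^{2/3}$.

## 1 Introduction

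The KPZ equation [KPZ86]

$$\partial_t h=D\,\partial_x^2h+\lambda(\partial_xh)^2+\sqrt{2D\chi}\,\dot W,\qquad h(0,\cdot)=h_0,\tag{1.1}$$

models a growing interface driven by a space-time white noise $\dot W$. Its *Cole–Hopf solution* is $h=\theta^{-1}\log Z$, where $\theta=\lambda/D$ and $\partial_tZ=D\partial_x^2Z+\theta\sqrt{2D\chi}\,Z\dot W$ with $Z(0,\cdot)=e^{\theta h_0}$. The process $Z$ is continuous and strictly positive [Wal86, Mue91]. For $\lambda=0$ we mean the solution of the linear equation (1.1).

The weak universality conjecture predicts that (1.1) describes one-dimensional lattice gases whose asymmetry is of order $N^{-1/2}$. Bertini and Giacomin [BG97] proved this for the weakly asymmetric simple exclusion process (WASEP), whose exponentiated height solves a linear equation [Gär88]. Later work includes three approaches.

- An approximate exponential transform covers longer jumps, under a constraint linking the asymmetric and symmetric rates [DT16, Yan23].
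- Energy solutions [GJ14, GJS15, GP18] cover many models with explicit invariant measures, started at or near equilibrium.
- Regularity structures [Hai14] cover stochastic PDEs with general nonlinearities [HQ18]. Huang, Matetski and Weber [HMW25] used them for WASEP on a circle, at any density and for initial data of Hölder regularity above $2/5$. Their Remark 1.3 leaves longer jumps and more general rates open.

The closest work to ours is that of Yang [Yan24], who adds to WASEP a configuration-dependent drift for which no invariant measure is known. With symmetric jumps at speed $N^2$, this drift has speed $N^\alpha$. Yang proves convergence for $\alpha=1$, at density $1/2$ and for initial data converging in every Hölder norm of exponent below $1/2$. He explains an obstruction to his method at $\alpha=5/4$. Convergence is predicted there up to the critical value $\alpha=3/2$, at which the drift changes $\lambda$.

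The aim of this article is to prove convergence in the whole range $\alpha\le 3/2$, for every local perturbation, every density and every continuous initial profile.

### 1.1 Model and main convergence result

Let $\mathbb T_N=\mathbb Z/N\mathbb Z$, $\mathbb T=\mathbb R/\mathbb Z$ and $\varepsilon=N^{-1/2}$. Configurations are $\eta\in\{0,1\}^{\mathbb T_N}$, and translations act on functions by $\tau_x\eta_y=\eta_{x+y}$. Fix an integer $R\ge1$ and rates $p(1),\dots,p(R)\ge0$ with $p(1)>0$.

A *move* $m=(x,\pi)$ consists of a site $x$ and a permutation $\pi$ of $\{0,\dots,R\}$. It sends the content of $x+y$ to $x+\pi(y)$, producing the configuration $\eta^m$. Its rate is

$$c_m=p_\pi+\varepsilon\,\tau_xa^N_\pi(\eta).$$

Here $p_\pi=p(z)$ if $\pi$ is the transposition of $0$ and $z$, and $p_\pi=0$ otherwise. With $\nabla_mF(\eta)=F(\eta^m)-F(\eta)$, the generator is

$$L=\sum_mc_m\nabla_m=S+\varepsilon\mathcal A,$$

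where $S$ generates the symmetric exclusion process with rates $p$.

**Assumption 1** *The functions $a^N_\pi$ depend only on the sites in $[-R,2R]$ and converge as $N\to\infty$, and all rates $c_m$ are non-negative. The particle density $\rho_N$ converges to $\rho\in(0,1)$.*

Let $\mathbf E_u$ be the expectation under the Bernoulli product measure of density $u$. Define the polynomial

$$j_N(u)=\sum_\pi\mathbf E_u\Big[a^N_\pi\sum_y(\pi(y)-y)\eta_y\Big],\qquad j=\lim_{N\to\infty}j_N,$$

and the constants

$$D=\sum_zz^2p(z),\qquad\lambda=-\tfrac12j''(\rho),\qquad\chi=\rho(1-\rho).\tag{1.2}$$

The height function satisfies $H_t(x)-H_t(x-1)=\eta_t(x)-\rho_N$. The value $H_t(x)$ decreases by one when a particle crosses the bond $(x,x+1)$ to the right, and increases by one when a particle crosses it to the left. We interpolate $H_t$ linearly.

**Theorem 1.1** *Let Assumption 1 hold. There are $b>0$ and constants*

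$$\mathsf c_N=-Nj_N(\rho_N)+O(N^{1/2}\log^bN),\qquad \mathsf v_N=N^{1/2}j_N'(\rho_N)+O(\log^bN),$$

*depending only on the rates, $N$ and $\rho_N$, with the following property. Suppose that the initial data are deterministic and that $\varepsilon H_0(N\cdot)$ converges uniformly to some $h_0\in\mathcal C(\mathbb T)$. Then*

$$h^N(t,x)=\varepsilon H_{N^2t}\big(N(x+\mathsf v_Nt)\big)-\mathsf c_Nt$$

*converges in law in $\mathcal D(\mathbb R_+,\mathcal C(\mathbb T))$ to the Cole–Hopf solution of (1.1) with the coefficients (1.2).*

**Remark 1.2** The Bernoulli measures are in general not invariant, yet they determine the limiting equation. The models of [Yan24] correspond to $a^N=a+N^{\alpha-3/2}\mathfrak d$. Random initial profiles converging in law are covered by conditioning.

**Remark 1.3** For WASEP with right rate $D$ and left rate $D+\gamma\varepsilon$, $\gamma\neq0$, one can take

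$$\mathsf c_N=N\gamma\rho_N(1-\rho_N)-\frac{\gamma^3\chi^2}{12D^2},\qquad\mathsf v_N=N^{1/2}\gamma(2\rho_N-1).$$

This follows from Gärtner's identity; see Remark 7.1. We thus recover [HMW25, Thm. 1.1] for all continuous initial data. In the normalisation of that theorem, with spin density $\varrho$, its constant tends to $-(1-\varrho^2)^2/24$.

**Remark 1.4** We do not treat the infinite line, or configuration-dependent rates of order one. The constants $\mathsf c_N$ and $\mathsf v_N$ are produced by a finite algorithm, but in general we identify only their leading terms. As argued heuristically in [Yan24], Bernoulli expectations should not determine the lower-order terms.

### 1.2 Methodology

As in [DT16, Yan23, Yan24], we exponentiate the height function and bootstrap its regularity with a stopping time. The exponential $Z$ solves a discrete heat equation up to a term which, in macroscopic units, is $NZg$ for a local function $g$. The choice of exponent makes $g$ effectively cubic in the density fluctuation. Its average over $\ell$ sites has size $\ell^{-3/2}$, so it becomes negligible only when $\ell\gg N^{2/3}$.

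We remove $g$ by adding a corrector to $Z$, in the spirit of the fluctuation-dissipation equations of [LY97]. The corrector is built by repeatedly inverting $S$ up to time $\ell^2$. There are two difficulties.

1. *The expansion diverges in the natural norm.* In the $\ell^1$ norm of the coefficients, each step costs $\varepsilon\ell$, which is large when $\ell\gg N^{1/2}$. The expensive terms raise the degree, however. The terms which lower it require two particles to meet and cost only $\varepsilon$. We introduce a weight on monomials for which both kinds of terms contract. This is a dual form of the correlation function method of [DPS89, FPSV91].

2. *Continuous initial data are too rough for the corrector.* We use a finite sequence of correctors with increasing ranges. Each controls the process long enough for the heat flow to produce the regularity required by the next.

### 1.3 Notation

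In Sections 2–6, space and time are microscopic, and we write $\rho,j,a_\pi$ for $\rho_N,j_N,a^N_\pi$. Put $\xi_x=\eta_x-\rho$ and $\xi_A=\prod_{x\in A}\xi_x$. Every function of $\eta$ has a unique expansion $F=\sum_AF(A)\xi_A$. We write $F^{(k)}$ for its part of degree $|A|=k$, and $\|F\|=\sum_A|F(A)|$. Then $|F(\eta)|\le\|F\|$ and $\mathbf E_{\rho+u}\xi_A=u^{|A|}$. A product $\xi_A\xi_B$ is a bounded combination of monomials $\xi_{A'}$ with $A\triangle B\subset A'\subset A\cup B$.

A function is *local* if its size and its range around the origin are bounded uniformly in $N$. Constants $C$ may depend on degrees, which stay bounded throughout. We write $a\lesssim b$ for $a\le Cb\log^CN$; bounds written with $C$, $O(\cdot)$ or $\asymp$ hide no logarithms. *Negligible* means $O(N^{-b})$ for every $b$.

We use $\nabla f(x)=f(x)-f(x-1)$ and $\Delta f(x)=\sum_zp(z)(f(x+z)+f(x-z)-2f(x))$. A configuration is *$(u,\beta)$-regular* if

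$$\Big|\sum_{x\in I}\xi_x\Big|\le u|I|+\beta|I|^{1/2}\qquad\text{for every interval }I\subset\mathbb T_N.$$

Finally, $\kappa=10^{-4}$, and $N$ is always large.

### 1.4 Structure of the article

Section 2 derives the semidiscrete equation. Section 3 contains bounds on the symmetric semigroup, and Section 4 the weighted estimate. The correctors are built in Section 5. Section 6 proves the a priori bounds, and Section 7 proves Theorem 1.1.

## 2 Semidiscrete equations from the particle system

Let $\theta=-j''(\rho)/(2D)$, $c_0=-j(\rho)$ and $v_0=-j'(\rho)$. For a constant $c$ to be chosen, set

$$h_t=\varepsilon H_t-\varepsilon^2ct,\qquad Z=e^{\theta h},\qquad U=(Z-1)/\theta.$$

Quotients by $\theta$ are defined by continuity at $\theta=0$. For a function $F$ of the configuration, write $[F](x)=Z(x)\tau_xF$. Then

$$\nabla U=\varepsilon[\zeta],\qquad\nabla[F]=[\mathcal DF],\tag{2.1}$$

where

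$$\zeta=\frac{1-e^{-\theta\varepsilon\xi_0}}{\theta\varepsilon},\qquad\mathcal DF=F-e^{-\theta\varepsilon\xi_0}\tau_{-1}F=(1-\tau_{-1})F+\theta\varepsilon\zeta\,\tau_{-1}F.$$

Note that $\zeta=(1+O(\varepsilon))\xi_0+O(\varepsilon)$ is affine in $\xi_0$.

**Lemma 2.1** *There are local functions $\mathfrak q,\mathfrak q',g_*,g_1$ such that*

$$\Delta U=\varepsilon\nabla[\mathfrak q],\qquad LU=\Delta U+\varepsilon^2[c_0+v_0\zeta+\mathcal D\mathfrak q'+g],\qquad g=g_*+\varepsilon g_1.$$

*The function $\mathfrak q'$ is homogeneous of degree one, and so is $\mathfrak q$ up to $\varepsilon$ times a local function. All monomials of $g_*$ have degree at least two, and the coefficients of $g_*^{(2)}$ sum to zero.*

*Proof.* The first identity holds with $\varepsilon[\mathfrak q](x)=\sum_zp(z)\sum_{y\le x<y+z}(U(y+z)-U(y))$. Let $\delta_m$ be the change of $H(0)$ under $m$. Since $SH=\Delta H$, a Taylor expansion gives $LU-\Delta U=\varepsilon^2[g_0+O(\varepsilon)]$, where

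$$g_0=\mathcal AH(0)+\frac\theta2\sum_mp_\pi\delta_m^2-\frac\theta2\sum_{z,\pm}p(z)\big(H(\pm z)-H(0)\big)^2.$$

Under $\mathbf E_{\rho+u}$ the single-site variances in the last two terms cancel, and

$$\mathbf E_{\rho+u}g_0=-j(\rho+u)-\theta Du^2=c_0+v_0u+O(u^3).$$

So the coefficients of $g_0$ in degrees $0,1,2$ sum to $c_0,v_0,0$. In particular $g_0^{(1)}=v_0\xi_0+(1-\tau_{-1})\mathfrak q'$ for a linear $\mathfrak q'$. Let $g_*$ be the part of $g_0$ of degree at least two. □

**Lemma 2.2** *Put $\tilde{\mathfrak q}=\mathfrak q+\varepsilon\mathfrak q'$. Then $L[F]=[\theta\varepsilon^2c_0F+\mathcal LF]$, where*

$$\mathcal LF=SF+\mathcal KF+\varepsilon\mathcal D\big(v_0F+\theta\tilde{\mathfrak q}\,\tau_1F\big)$$

*and*

$$\begin{aligned}\mathcal KF={}&\varepsilon\big(\mathcal A-v_0(1-\tau_{-1})\big)F+\sum_mc_m(e^{\theta\varepsilon\delta_m}-1)\nabla_mF\\&-\theta\varepsilon\tilde{\mathfrak q}\,(\tau_1-1)F+\theta\varepsilon^2v_0\zeta(1-\tau_{-1})F+\theta\varepsilon^2gF.\end{aligned}\tag{2.2}$$

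*Proof.* The product rule and Lemma 2.1 give

$$L[F]=\Big[LF+\sum_mc_m(e^{\theta\varepsilon\delta_m}-1)\nabla_mF+\big(\theta\varepsilon\mathcal D\tilde{\mathfrak q}+\theta\varepsilon^2(c_0+v_0\zeta+g)\big)F\Big].$$

Now use the two identities

$$(\mathcal D\tilde{\mathfrak q})F=\mathcal D(\tilde{\mathfrak q}\tau_1F)-\tilde{\mathfrak q}(\tau_1-1)F,\qquad(1-\tau_{-1})F+\theta\varepsilon\zeta F=\mathcal DF+\theta\varepsilon\zeta(1-\tau_{-1})F.\qquad□$$

**Definition 2.3** A *corrector* consists of functions $\Psi,\Phi,\mathcal R$ and bounded constants $c,v$ such that

$$g+\mathcal L\Psi=(c-c_0)(1+\theta\varepsilon^2\Psi)+(v-v_0)\zeta+\mathcal D\Phi+\mathcal R.\tag{2.3}$$

Let $\Omega$ be a translation-invariant set of configurations and $\mu\in[\varepsilon,1/\log N]$. The corrector is *$\mu$-small on $\Omega$* if there are numbers $\mu_m$ such that, on $\Omega$,

$$\varepsilon|\Psi|\le\mu,\qquad|\Phi|\le\mu,\qquad\varepsilon|\nabla_m\Psi|\le\mu_m,\qquad\sum_m\mu_m\le\mu.$$

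Given a corrector, put $\tilde U=U+\varepsilon^2[\Psi]$ and $\mathfrak L=\Delta+\varepsilon v\nabla$. Lemmas 2.1 and 2.2 give

$$d\tilde U=\big(\mathfrak LU+\varepsilon^2[\mathcal R]+\varepsilon^2\nabla[\Phi+\mathfrak q']\big)dt+d\mathcal M,$$

where $\mathcal M$ is the Dynkin martingale.

Suppose that the corrector is $\mu$-small on $\Omega$, that $\eta\in\Omega$ and that $h$ is bounded. By (2.1), $\varepsilon^2[\mathfrak q']$ is $\varepsilon\nabla$ of a finite combination of translates of $U$, up to $O(\varepsilon^3)$. Moreover $\Delta$ is $\nabla^2$ composed with a finite convolution. Hence

$$d\tilde U=\big(\mathfrak L\tilde U+\varepsilon^2[\mathcal R]+\nabla e_1+\nabla^2e_2\big)dt+d\mathcal M,\qquad|e_1|\le C\varepsilon^2\mu,\quad|e_2|\le C\varepsilon.\tag{2.4}$$

The jumps of $\tilde U$ satisfy

$$\nabla_m\tilde U(x)=\varepsilon Z(x)\nabla_mH(x)+e(m,x),\qquad\sup_m\sum_x|e(m,x)|+\sup_x\sum_m|e(m,x)|\le C\varepsilon\mu.\tag{2.5}$$

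## 3 Properties of the symmetric semigroup

Let $P_s=e^{sS}$. By self-duality, $P_s\xi_A=\sum_BP_s(A,B)\xi_B$, where $P_s(A,B)$ is the symmetric transition kernel of $|A|$ exclusion particles. We use the following correlation inequality [Lig85, Prop. VIII.1.7]. For the symmetric exclusion process started from a deterministic configuration,

$$\mathbb E\prod_{x\in B}\eta_s(x)\le\prod_{x\in B}\mathbb E\,\eta_s(x),\tag{3.1}$$

and the same holds for holes.

Throughout, $r=\sqrt{1+s}\le N^{3/4}$, and $d_0(B)$ is the smallest distance between two points of $B$. Coupling bounds like the second one below are standard; see [FPSV91, EFX23].

**Lemma 3.1** *Let $|A|=k$ and $f(B)=P_s(A,B)$.*

1. *One has $f(B)\le Cr^{-k}$. The sets which cannot be obtained from $A$ by moving each point at most $r\log^2N$ have negligible total mass.*
2. *If $B'$ is obtained from $B$ by moving each point at most $d$, then $\|P_s(\xi_B-\xi_{B'})\|\le Cd/r$ and $|f(B)-f(B')|\le Cdr^{-k-1}$.*
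3. *If $d_0(B)$ exceeds a large constant, all second differences of $f$ near $B$, in the positions of the points, are $\lesssim r^{-k-1}(1/d_0(B)+1/r)$.*

*Proof.* Part 1 follows from (3.1) and the bounds for a single random walk.

For part 2 it suffices to move one point. Run the two processes with the same clocks, except on the bond joining the two discrepancies, where the clocks are independent. The difference of the discrepancy positions is then a random walk with rates $2p$, and the processes merge when it hits zero. From distance one this fails to happen by time $s$ with probability at most $C/r$ [Spi76, §32]. The triangle inequality gives the first bound. For the second, write $P_s=P_{s/2}P_{s/2}$ and use symmetry and part 1.

For part 3 let $t=\min(s/2,\,d_0(B)^2/\log^4N)$. If $t<1$, part 2 suffices. Otherwise the particles started near $B$ move at most $d_0(B)/4$ up to time $t$, except with negligible probability, and so they do not interact. Up to a negligible error, $f$ is therefore the convolution of $P_{s-t}(A,\cdot)$ with $k$ independent random walk kernels at time $t$. Put one difference on these kernels, at cost $Ct^{-1/2}$, and bound the other by part 2. □

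**Lemma 3.2** *Fix $\delta>0$ and $k$. Let $\eta$ be $(u,\beta)$-regular with $\beta\ge\log N$, and put $Y=\min(1,u+\beta N^\delta r^{-1/2})$. For $|A|=k$,*

$$|P_s\xi_A(\eta)|\le CY^k,\qquad|\nabla_mP_s\xi_A(\eta)|\le CY^k/r.$$

*The second quantity is negligible unless $m$ is within distance $2r\log^2N$ of $A$.*

*Proof.* Start the symmetric process from $\eta$. The mean of $\sum_{x\in I}\xi_x$ at a later time is an average of the initial sums over translates of $I$. By (3.1), Hoeffding's inequality applies to this sum. Thus at any fixed time the configuration is $(u,2\beta)$-regular, except with negligible probability.

The first bound is trivial if $r\le N^{2\delta}$. Otherwise, split $\mathbb T_N$ into intervals of length comparable to $r'=rN^{-2\delta}$, and let $\Pi$ average over all permutations preserving each interval. On one interval, the average of the monomials of degree $i$ is a normalised elementary symmetric polynomial. By Newton's identities it is at most $C(|\bar\xi|+r'^{-1/2})^i$, where $\bar\xi$ is the mean of $\xi$ on the interval. Hence $|\Pi\xi_B|\le CY^k$ on $(u,2\beta)$-regular configurations when $|B|=k$. It follows that $|P_t\Pi F(\eta)|\le CY^k\|F\|$ for all $t$ and all $F$ of degree $k$.

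Fix an integer $n>k/\delta$ and put $Q=(1-\Pi)P_{s/n}$. Lemma 3.1 gives $\|QF\|\lesssim(r'/r)\|F\|$, so $\|QF\|\le N^{-\delta}\|F\|$. The first bound now follows from

$$P_s=\sum_{i=0}^{n-1}P_{s/n}^{\,n-1-i}\,\Pi P_{s/n}Q^i+Q^n.$$

For the second bound, write $m$ as a product of boundedly many transpositions. For each of them, use the coupling of Lemma 3.1 up to time $s/2$. It fails with probability at most $C/r$, and on that event we apply the first bound to $P_{s/2}\xi_A$. The last assertion follows from Lemma 3.1(1). □

## 4 Weighted bounds on the operator $\mathcal K$

Identify $\mathbb T_N$ with the integers in $(-N/2,N/2]$. All sets in this section lie at distance $o(N)$ from the origin, up to terms of negligible total mass. For $X\in[N^{-1},1]$ and $A=\{x_1<\dots<x_k\}$, define

$$\omega(A)=X^{k\wedge2}\prod_{i=1}^{k-2}\Big(X+\frac1{x_{i+2}-x_i}\Big),\qquad\|F\|_X=\sum_A|F(A)|\,\omega(A).$$

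Thus a well-separated set has weight about $X^k$, while a single cluster has weight about $X^2$. For $X=1$ this norm is equivalent to $\|F\|$.

**Lemma 4.1**

1. *One has $X^{|A|}\le\omega(A)\le CX^{|A|\wedge2}$. Moving points by bounded distances changes $\omega$ by a bounded factor.*
2. *If $z\notin B$, then $\omega(B\cup\{z\})\asymp(X+1/d)\,\omega(B)$. Here $d$ is the distance from $z$ to the second nearest point of $B$, and $d=\infty$ if $|B|\le1$.*
3. *If $B$ and $B'$ agree outside a window of bounded length, then $\omega(B')\le CX^{-2}\omega(B)$.*

*Proof.* Part 1 is clear. For part 2, let $t_1,t_2,t_3$ be the diameters of the three consecutive triples containing $z$, from left to right, with the value $\infty$ for missing triples. They replace two triples whose diameters are comparable to $t_1\vee t_2$ and $t_2\vee t_3$. Since $t_2\le t_1+t_3$, the ratio of the weights is comparable to $X+1/\min_it_i$, and $\min_it_i\asymp d$.

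For part 3, start from the points outside the window and add the others one at a time. By part 2, each of the first two contributes a factor between $X/C$ and $C$. Each later one contributes a factor comparable to one. □

Let $d_i(B)$, for $i=1,2$, be one plus the distance from the origin to the $i$-th nearest point of $B$.

**Lemma 4.2** *Let $A\subset[-N^{4/5},N^{4/5}]$ with $|A|=k\ge2$. Put*

$$\langle\phi\rangle=\frac{1}{r^{k}\omega(A)}\sum_B\omega(B)\phi(B),$$

*where $B$ runs over the sets obtained from $A$ by moving each point at most $\Lambda=2r\log^2N$. Then*

$$\langle1\rangle\lesssim1,\qquad\langle1/d_0\rangle+\langle1/d_1\rangle\lesssim r^{-1},\qquad\langle1/(d_1d_2)\rangle\lesssim r^{-2}.$$

*Proof.* Write $B=\{y_1<\dots<y_k\}$, so that $|y_i-x_i|\le\Lambda$, and put $w_i=y_{i+1}-y_i$. Each of the four functions is bounded by a finite sum of terms

$$C(1+|y_n|)^{-a}w_{n'}^{-a'},$$

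with $(a,a')=(0,0),(0,1),(1,0),(1,1)$ respectively. We sum over $y_n$ and the $k-1$ gaps, each of which takes $O(\Lambda)$ values.

Consider the $i$-th factor of $\omega(B)$. If $x_{i+2}-x_i\ge4\Lambda$, it is at most twice the $i$-th factor of $\omega(A)$. Otherwise bound it by $X+1/w_i$ when $i<n'$, and by $X+1/w_{i+1}$ when $i\ge n'$. These gaps are distinct and differ from $w_{n'}$. Averaging over such a gap gives $\lesssim X+1/r\lesssim X+1/(x_{i+2}-x_i)$. The averages over $y_n$ and $w_{n'}$ give $\lesssim r^{-a-a'}$. □

Put $\mathcal G_\ell=\int_0^{\ell^2}P_s\,ds$. The following is the main estimate.

**Proposition 4.3** *Let $A$ be as in Lemma 4.2 and $1\le\ell\le N^{0.74}$. There is a decomposition*

$$\mathcal K\mathcal G_\ell\xi_A=K_-+K_0+K_1+K_2,$$

*independent of $X$, in which $K_i$ has only monomials of degree at least $k+i$ for $i=0,1,2$, and*

$$\|K_-\|_X\lesssim\varepsilon X^{-2}\omega(A),\qquad\|K_0\|_X\lesssim(\varepsilon^2\ell+\varepsilon^3\ell^2)\,\omega(A),$$

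$$\|K_i\|_X\lesssim(\varepsilon\ell X+\varepsilon)^i\,\omega(A)\qquad(i=1,2).$$

*In particular, if $\gamma=\varepsilon\ell X+\varepsilon X^{-2}\le1$, then $\|\mathcal K\mathcal G_\ell\xi_A\|_X\lesssim\gamma\,\omega(A)$.*

*Proof.* Fix $s\le\ell^2$ and put $f=P_s\xi_A$. Only the sets $B$ of Lemma 4.2 matter; the negligible rest goes into $K_-$. Below, all norms are divided by $\omega(A)$.

Call a sum of terms $\alpha(B)\xi_{B'}$ *minor* if each $B$ contributes boundedly many terms, $B'$ agrees with $B$ outside a bounded window, and

$$|\alpha(B)|\lesssim r^{-k-1}\big(1/d_0(B)+1/d_1(B)+1/r\big).$$

By Lemmas 4.1(3) and 4.2, a minor sum has norm $\lesssim X^{-2}r^{-2}$.

**Step I: the first term of (2.2).** For $m=(x,\pi)$, let $\pi_m$ be the induced permutation of the sites and $a_m=\tau_xa_\pi$. Then

$$\mathcal Af=\sum_B\sum_m\big(f(\pi_mB)-f(B)\big)a_m\xi_B.$$

Call $B$ *sparse* if $d_0(B)$ exceeds a large constant. The other sets give a minor sum, by Lemma 3.1(2). For sparse $B$, each move affects at most one point $y\in B$. Let $\partial_yf(B)$ be the forward difference in that point. By Lemma 3.1(3), up to a minor sum,

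$$\mathcal Af=\sum_{B\text{ sparse}}\ \sum_{y\in B}\partial_yf(B)\,\xi_{B\setminus y}\,\tau_y\tilde\jmath,\qquad\tilde\jmath=\sum_m\pi_m(0)\,a_m\xi_0.$$

Since $\sum_y(\pi(y)-y)=0$, translation invariance gives $\mathbf E_{\rho+u}\tilde\jmath=j(\rho+u)$. We split $\tilde\jmath$ by degree.

- *The constant part.* Fix $B\setminus y$ and sum over $y$. The sum telescopes around the circle. What remains are differences of $f$ across the boundedly many short arcs on which $B$ is not sparse. This is a minor sum.
- *The linear part.* Its coefficients sum to $j'(\rho)$. By Lemma 3.1(3), it contributes $j'(\rho)\sum_{B\text{ sparse}}\sum_y\partial_yf(B)\xi_B$ up to a minor sum. The coefficient of $\xi_B$ in $(1-\tau_{-1})f$ is $f(B)-f(B+1)$. So, by the same lemma, this contribution equals $v_0(1-\tau_{-1})f$ up to a minor sum.
- *The higher part.* It replaces $y$ by at least two nearby points. By Lemma 4.1, the weight is multiplied by at most $C(X+1/d_0(B))$. These terms have degree at least $k+1$ and norm $\lesssim r^{-1}(X+1/r)$.

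**Step II: the other terms of (2.2).** Fix a bounded window around the origin containing the supports of all local functions involved. The second term of (2.2) involves only sets $B$ meeting the window, so it is $\varepsilon$ times a minor sum.

The third and fourth terms have coefficients $O(\varepsilon r^{-k-1})$ and multiply $\xi_B$ by a linear function plus $\varepsilon$ times a local function. Sets meeting the window again give $\varepsilon$ times a minor sum. For the other sets, the linear function raises the degree and multiplies the weight by at most $C(X+1/d_1)$, which gives norm $\lesssim\varepsilon r^{-1}(X+1/r)$. The local function does not lower the degree and gives norm $\lesssim\varepsilon^2/r$.

For $\theta\varepsilon^2g_*f$ there are three cases.

- If $B$ misses the window, the degree rises by at least two and the weight is multiplied by at most $C(X+1/d_1)(X+1/d_2)$. The norm is $\lesssim\varepsilon^2(X+1/r)^2$.
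- If $B$ has one point in the window, every resulting monomial has at least one point there. The degree does not drop and the weight grows by at most a constant factor. The norm is $\lesssim\varepsilon^2/r$.
- If $B$ has at least two points in the window, the norm is $\lesssim\varepsilon^2X^{-2}r^{-2}$.

Finally consider $\theta\varepsilon^3g_1f$. Sets missing the window give degree at least $k$ and norm $\lesssim\varepsilon^3$. The other sets give $\varepsilon$ times a minor sum, because $\varepsilon^2r\le1$.

**Step III.** We have obtained the norms

$$\varepsilon X^{-2}r^{-2},\qquad\varepsilon^2/r+\varepsilon^3,\qquad\varepsilon r^{-1}(X+1/r),\qquad\varepsilon^2(X+1/r)^2$$

for terms of arbitrary degree and of degree at least $k$, $k+1$ and $k+2$ respectively. Integrating over $s\le\ell^2$ gives the decomposition. The last assertion follows from $\varepsilon^2\ell=(\varepsilon\ell X)(\varepsilon/X)$ and $\varepsilon^3\ell^2=(\varepsilon\ell X)^2\varepsilon X^{-2}$. □

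## 5 Construction of the correctors

We use two identities. Since $S\mathcal G_\ell=P_{\ell^2}-1$, Lemma 2.2 gives

$$F+\mathcal L\mathcal G_\ell F=P_{\ell^2}F+\mathcal K\mathcal G_\ell F+\mathcal D\big(\varepsilon(v_0+\theta\tilde{\mathfrak q}\tau_1)\mathcal G_\ell F\big).\tag{5.1}$$

For $F=\sum_yF_y\xi_y$ of degree one, put $\Sigma F=\sum_yF_y(H(y)-H(0))$. Then

$$F=\Big(\sum_yF_y\Big)\xi_0+\mathcal D\Sigma F-\theta\varepsilon\zeta\,\tau_{-1}\Sigma F.\tag{5.2}$$

A single application of (5.1) gives a corrector for very short times.

**Lemma 5.1** *There is a corrector with $c=c_0$ and $v=v_0$ which is $N^{-0.01}$-small on all configurations. For every $u\ge0$, it satisfies $|\mathcal R|\le C(u\wedge1)^3+N^{-0.09}$ on $(u,N^\kappa)$-regular configurations.*

*Proof.* Take $\ell=N^{0.1}$ and $\Psi=\mathcal G_\ell g_*$. Then $\|\Psi\|+\sum_m\|\nabla_m\Psi\|\le C\ell^2$, which gives smallness. By (5.1),

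$$\mathcal R=P_{\ell^2}g_*+\mathcal K\mathcal G_\ell g_*+\varepsilon g_1.$$

The last two terms have norm $\lesssim\varepsilon\ell$ by Proposition 4.3 with $X=1$. The coefficients of $g_*^{(2)}$ sum to zero, so $\|P_{\ell^2}g_*^{(2)}\|\le C/\ell$ by Lemma 3.1(2). Lemma 3.2 bounds the parts of degree at least three. □

**Proposition 5.2** *Let $N^{0.001}\le M\le N$, and let $\Omega_M$ be the set of $(M^{-1/2},2M^\kappa)$-regular configurations. There is a corrector which is $M^{-0.01}$-small on $\Omega_M$ and satisfies*

$$|c-c_0|+|v-v_0|\lesssim\varepsilon,\qquad|\mathcal R|\le M^{-1.009}\quad\text{on }\Omega_M.$$

*Proof.* We use $\varepsilon\le M^{-1/2}$ throughout. We run the same iteration twice, with the following scales $\ell_k$ and weights $b_k$. Only the parameters for degree two differ between the runs.

| $k$ | $2$, run I | $2$, run II | $3$ | $4$ | $5$ | $\ge6$ |
|---|---|---|---|---|---|---|
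| $\log_M\ell_k$ | $0.675$ | $0.735$ | $0.675$ | $0.61$ | $0.55$ | $0.495$ |
| $\log_Mb_k$ | $0.225$ | $0.275$ | $0$ | $-0.21$ | $-0.36$ | $-0.47$ |

Take $X=M^{-0.225}$ in run I and $X=M^{-0.245}$ in run II. Then $\gamma=\varepsilon\ell_2X+\varepsilon X^{-2}$ is at most $2M^{-0.05}$ and $2M^{-0.01}$ respectively. Define

$$\|F\|_*=b_2X^{-2}\|F\|_X+\sum_{k\ge4}b_k\|F^{(k)}\|.$$

Since $b_2X\ge1$, we have $\|F\|_X\le X^3\|F\|_*$ and $\|F^{(k)}\|\le\|F\|_*/b_k$ for all $k\ge2$.

**Step I: contraction.** For $F$ supported in $[-\ell_2\log^3N,\ell_2\log^3N]$, put

$$\mathcal TF=\sum_{k\ge2}\mathcal K\mathcal G_{\ell_k}F^{(k)}-\theta\varepsilon\zeta\,\tau_{-1}\Sigma F^{(1)}.$$

We claim that

$$\|\mathcal TF\|_X\lesssim\gamma\|F\|_X,\qquad\|\mathcal TF\|_*\lesssim M^{-0.005}\|F\|_*,\tag{5.3}$$

$$\|(\mathcal TF)^{(0)}+(\mathcal TF)^{(1)}\|_X\lesssim\varepsilon X^{-2}\|F\|_X+\|F^{(1)}\|_X.\tag{5.4}$$

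For $F=\xi_y$, the function $\mathcal TF$ has a part of degree two with $X$-norm at most $C\varepsilon|y|X^2$. The rest has lower degree and $X$-norm at most $C(\varepsilon+\varepsilon^2|y|X)$. This gives all three bounds in degree one.

In degree $k\ge2$, the first bound in (5.3) and the bound (5.4) follow from Proposition 4.3. The same proposition with $X=1$ gives, for $|A|=k$,

$$\sum_{i\ge4}b_i\|(\mathcal T\xi_A)^{(i)}\|\lesssim\varepsilon b_4+M^{-0.03}b_{k\vee4}+\varepsilon\ell_kb_{(k+1)\vee4}+(\varepsilon\ell_k)^2b_{k+2}.$$

By the table, the right side is at most $CM^{-0.005}b_k\le CM^{-0.005}\|\xi_A\|_*$. This proves the claim.

**Step II: iteration.** Suppose that $F_0$ has no constant term, that $\|F_0\|_*\lesssim1$ and $\|F_0^{(1)}\|\lesssim\varepsilon$, and that $F_0$ is supported within $C\ell_2\log^2N$ of the origin up to negligible terms. Put $F_{n+1}=\mathcal TF_n$ for $n<500$. Each step enlarges the support by $O(\ell_2\log^2N)$, up to negligible terms. We move those terms into $\mathcal R$, so Step I applies every time.

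Let $\bar F=\sum_{n<500}F_n$. Summing (5.1) and (5.2) gives

$$F_0+\mathcal L\Psi=c'+v'\xi_0+\sum_{k\ge2}P_{\ell_k^2}\bar F^{(k)}+F_{500}+\mathcal D\Phi,\tag{5.5}$$

up to negligible terms, where

$$\Psi=\sum_{k\ge2}\mathcal G_{\ell_k}\bar F^{(k)},\qquad\Phi=\varepsilon(v_0+\theta\tilde{\mathfrak q}\tau_1)\Psi+\Sigma\bar F^{(1)}.$$

Here $c'=\bar F^{(0)}$, and $v'$ is the sum of the coefficients of $\bar F^{(1)}$.

By (5.3), $\|\bar F\|_*\lesssim1$ and $\|F_{500}\|\lesssim M^{0.47-2.5}$. Since $\|F_n\|_X\lesssim X^3$, the bound (5.4) gives $|c'|+\|\bar F^{(1)}\|\lesssim\varepsilon$.

On $\Omega_M$, Lemma 3.2 applies with $Y\le C\min(1,M^{2\kappa}r^{-1/2})$ for $r\le M$. Therefore

$$|P_{\ell_k^2}\bar F^{(k)}|\lesssim b_k^{-1}\big(M^{2\kappa}\ell_k^{-1/2}\big)^k\le M^{-1.0092}\tag{5.6}$$

for $k\ge3$ in both runs, and also for $k=2$ in run II. Integrating Lemma 3.2 over $s$ gives

$$\sup_{\Omega_M}|\Psi|+\sum_m\sup_{\Omega_M}|\nabla_m\Psi|\lesssim M^{8\kappa}\max_k\,b_k^{-1}\ell_k^{(2-k/2)_+}\le M^{0.471}.\tag{5.7}$$

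Finally, $|\Sigma\bar F^{(1)}|\lesssim\varepsilon M^\kappa\ell_2^{1/2}$ on $\Omega_M$. Hence $|\Phi|\le M^{-0.02}$ there.

**Step III: the input of run I.** Let $X$ be as in run I and $\ell_0=1/X$. Apply (5.1) to $g_*$ with $\ell=\ell_0$. The contribution to $\Psi$ has norm $O(M^{0.45})$, and so does the sum over $m$ of the norms of its gradients. The function $g$ is replaced by

$$P_{\ell_0^2}g_*+F',\qquad F'=\mathcal K\mathcal G_{\ell_0}g_*+\varepsilon g_1.$$

Proposition 4.3 with $X=1$ shows that $\|F'\|\lesssim\varepsilon\ell_0$, and that the part of $F'$ of degree at most one has norm $\lesssim\varepsilon$. We move the constant term into $c$ and call the rest of $P_{\ell_0^2}g_*+F'$ the input $F_0$.

The non-constant part of $F'$ has $X$-norm $\lesssim\varepsilon X+\varepsilon\ell_0X^2\lesssim X^3$. Also $\|P_{\ell_0^2}g_*^{(2)}\|_X\le CX^2/\ell_0=CX^3$. For $|B|\ge3$ we have $\omega(B)\le CX^2(X+1/d_0(B))$. So Lemma 3.1(1) and Lemma 4.2 with $X=1$ bound the $X$-norm of the rest of $P_{\ell_0^2}g_*$ by $\lesssim X^3$. Thus $\|F_0\|_*\lesssim1$, and Step II applies.

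**Step IV: the input of run II.** The only term of run I not covered by (5.6) is $Q=P_{\ell_2^2}\bar F^{(2)}$. We estimate its parts separately:

- the part coming from $g_*^{(2)}$ has norm at most $C/\ell_2$, by Lemma 3.1(2);
- the part coming from $F'$ has norm $\lesssim\varepsilon\ell_0\le M^{-0.275}$;
- the part coming from $F_n$, $n\ge1$, has norm $\lesssim X^{-2}\gamma X^3\lesssim M^{-0.275}$, by (5.3).

Hence $\|Q\|_*\lesssim1$ with the parameters of run II. Apply Step II with $F_0=Q$.

Add the identities from the first application of (5.1) and from the two runs, and express $\xi_0$ through $\zeta$. This gives (2.3) with $|c-c_0|+|v-v_0|\lesssim\varepsilon$. The remainder consists of the terms (5.6), the two terms $F_{500}$, negligible terms, and $-\theta\varepsilon^2(c-c_0)\Psi$. By (5.7), the last is $\lesssim\varepsilon^3M^{0.471}\le M^{-1.029}$ on $\Omega_M$. Smallness follows from (5.7) and the bound on $\Phi$. □

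## 6 A priori bounds

Fix $T>0$ and $\mathfrak m>\|h_0\|_\infty+2$. Constants may now depend on both. "With high probability" means with probability tending to one.

Since $p(1)>0$, the operator $\mathfrak L$ generates a random walk with drift $\varepsilon v$. Its kernel $G_t$ satisfies the standard bounds, for $t\le TN^2$ and $i\le2$,

$$\|\nabla^iG_t\|_{\ell^1}\le C(1+t)^{-i/2},\qquad\int_0^t\|G_s\|_{\ell^2}^2ds\le C\sqrt{1+t},\qquad\int_0^t\|G_s(\cdot+d)-G_s\|_{\ell^2}^2ds\le C|d|.\tag{6.1}$$

**Proposition 6.1** *Take a corrector which is $\mu$-small on $\Omega$. Let $\sigma\le TN^2$ be a stopping time such that $\eta_t\in\Omega$ and $\|h_t\|_\infty\le\mathfrak m+1$ for $t\le\sigma$. Put*

$$I_t=\varepsilon^2\int_0^tG_{t-s}*[\mathcal R]_s\,ds,\qquad\mathcal N_t=\int_0^{t\wedge\sigma}G_{t-s}*d\mathcal M_s.$$

*With high probability, $U_t=G_t*U_0+I_t+J_t$ for all $t\le\sigma$, where*

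$$\|J_t-\mathcal N_t\|_\infty\le C(\mu+\varepsilon\log N),\qquad\|\mathcal N_t\|_\infty\le C\varepsilon(1+t)^{1/4}\log^2N,$$

$$|J_t(x)-J_t(y)|\le C\varepsilon|x-y|^{1/2}\log^2N.$$

*Proof.* Apply Duhamel's formula to (2.4). By (6.1), the term $e_2$ and the difference $\tilde U-U$ contribute $O(\varepsilon\log N)$. The term $e_1$ contributes $O(\mu)$, with gradient $O(\varepsilon^2\mu\log N)$. Its increments are thus $O(\varepsilon|x-y|^{1/2})$ for $|x-y|\le N$.

By (2.5) and the Cauchy–Schwarz inequality, before $\sigma$ the martingale $\sum_x\varphi(x)\mathcal M(x)$ has bracket rate at most $C\varepsilon^2\|\varphi\|_{\ell^2}^2$. Its jumps are at most $C\varepsilon\|\varphi\|_\infty$. Freedman's inequality [Fre75] and (6.1) give the stated bounds on $\mathcal N_t$ and its increments for fixed $t,x,y$, except with negligible probability.

Take a union bound over a time grid of mesh $N^{-10}$. With high probability no grid interval contains two jumps, and then $\mathcal N$ varies by $O(\varepsilon)$ on each interval. □

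While $h$ is bounded, the increments of $U$ and of $\varepsilon H$ are comparable. So Proposition 6.1 yields regularity of the configuration.

We say that the profile is *frozen up to time $t_1$ with constants $(c,v)$* if

$$\sup_{t\le t_1}\sup_x\big|\varepsilon H_t(x)-\varepsilon^2ct-h_0\big((x+\varepsilon vt)/N\big)\big|\to0\quad\text{in probability}.$$

A configuration is *$M$-admissible* if it is $(M^{-1/2}/\log N,\log^3N)$-regular. The initial data below are as in Theorem 1.1.

**Lemma 6.2** *The profile is frozen up to time $N^{1.02}$ with constants $(c_0,v_0)$. With high probability, the configuration at that time is $M$-admissible for every $M\le N^{0.01}$.*

*Proof.* Use the corrector of Lemma 5.1. Fix a small $\alpha>0$ and put $u(t)=\alpha\sqrt{N/t}$. Let $\sigma$ be the first time at which $\|h_t\|_\infty\ge\mathfrak m$ or $\eta_t$ is not $(u(t),N^\kappa)$-regular, truncated at $N^{1.02}$.

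Since $h_0$ is continuous, $U_0$ oscillates by $o(1)$ on intervals of length $N^{0.6}$. The kernel $\nabla G_t$ has sum zero and negligible mass outside such an interval. So $\varepsilon^{-1}\|\nabla G_t*U_0\|_\infty=o(1)\sqrt{N/t}$, uniformly in $t\le N^{1.02}$.

We have $\int_0^\infty(u(s)\wedge1)^3ds\le C\alpha^2N$ and $(u(s)\wedge1)^3\le\alpha^2N/s$. Splitting the time integral at $t/2$, Lemma 5.1 gives, for $t\le\sigma$,

$$\|I_t\|_\infty\le C\alpha^2+o(1),\qquad\varepsilon^{-1}\|\nabla I_t\|_\infty\le C\alpha^2\sqrt{N/t}+CN^{-0.08},$$

with $C$ independent of $\alpha$.

Now apply Proposition 6.1 with $\alpha$ small. With high probability, for all $t\le\sigma$ the configuration is $(u(t)/2,C\log^2N)$-regular and

$$\|U_t-G_t*U_0\|_\infty\le C\alpha^2+o(1).$$

Also $G_t*U_0=U_0(\cdot+\varepsilon v_0t)+o(1)$ uniformly. Neither stopping condition is met, so $\sigma=N^{1.02}$. Since $\alpha$ is arbitrary, the lemma follows. □

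**Lemma 6.3** *Let $N^{0.001}\le M\le N$, let $\eta_0$ be $M$-admissible, and use the corrector of Proposition 5.2. Let $\sigma$ be the first time at which $\|h_t\|_\infty\ge\mathfrak m$ or $\eta_t$ is not $(M^{-1/2},M^\kappa)$-regular, truncated at $\min(NM^{1.004},TN^2)$.*

1. *One has $\|I_t\|_\infty\le CM^{-0.005}$ for $t\le\sigma$. With high probability, $\sigma$ is not caused by loss of regularity.*
2. *The profile is frozen up to time $\min(NM^{1.004},N^{1.999})$ with the constants of this corrector.*
3. *If $NM^{1.004}\le N^{1.999}$, then with high probability the configuration at time $NM^{1.004}$ is $M^{1.002}$-admissible.*

*Proof.* For $t\le\sigma$ the configuration lies in $\Omega_M$. Hence

$$\|I_t\|_\infty\le C\varepsilon^2tM^{-1.009}\le CM^{-0.005},\qquad\varepsilon^{-1}\|\nabla I_t\|_\infty\le C\varepsilon\sqrt t\,M^{-1.009}\le CM^{-0.507}.$$

Convolution with $G_t$ preserves bounds on increments. By Proposition 6.1, with high probability $\eta_t$ is $(CM^{-1/2}/\log N,C\log^3N)$-regular for all $t\le\sigma$. This is strictly better than the threshold, which proves part 1.

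For $t\le N^{1.999}$ we have $J_t=o(1)$ and $G_t*U_0=U_0(\cdot+\varepsilon vt)+o(1)$ uniformly. So the level $\mathfrak m$ is not reached, and part 2 follows.

At $t=NM^{1.004}$ we have $\varepsilon^{-1}\|\nabla G_t*U_0\|_\infty\le CM^{-0.502}$. The configuration is then $(CM^{-0.502},C\log^2N)$-regular, which gives part 3. □

From now on, $(c,v)$ are the constants of Proposition 5.2 for $M_0=N^{0.997}$.

**Proposition 6.4** *There is a deterministic $t_*=o(N^2)$ such that the profile is frozen up to time $t_*$ with constants $(c,v)$, and $\eta_{t_*}$ is $M_0$-admissible with high probability.*

*Proof.* Define $M_i$ by $M_i^{1.002}=M_{i-1}$, and let $n$ be the first index with $M_n\le N^{0.01}$. It does not depend on $N$. For $1\le i\le n$, put $t_i=NM_i^{1.004}\le N^{1.999}$, and let $(c^{(i)},v^{(i)})$ be the constants for $M_i$.

We first compare the constants. Since $|v^{(i)}-v|\lesssim\varepsilon$, we have $\varepsilon|v^{(i)}-v|t_i=o(N)$. Next, start the process from a configuration with $|H_0|\le1$, which is admissible for every $M$. Apply Lemma 6.3(2) once with $M_i$ and once with $M_0$. Both

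$$\varepsilon H_{t_i}(0)-\varepsilon^2c^{(i)}t_i\qquad\text{and}\qquad\varepsilon H_{t_i}(0)-\varepsilon^2c\,t_i$$

tend to zero in probability. Hence $\varepsilon^2(c^{(i)}-c)t_i\to0$. We may therefore use $(c,v)$ in Lemma 6.3(2) for every $M_i$. We may also use $(c,v)$ in Lemma 6.2, because $|c-c_0|+|v-v_0|\lesssim\varepsilon$.

Apply Lemma 6.2, and then Lemma 6.3 with $M_n,\dots,M_1$ in turn. At each restart we use the Markov property and remove the deterministic horizontal and vertical shifts. The new initial profile converges to $h_0$ in probability, so the lemmas apply after conditioning on it. Take $t_*=N^{1.02}+t_1+\dots+t_n$. □

## 7 Proof of the main convergence result

Set $\mathsf c_N=Nc$ and $\mathsf v_N=-N^{1/2}v$. Proposition 5.2 gives the stated bounds on these constants. By Proposition 6.4 and the Markov property, we may assume that $\eta_0$ is $M_0$-admissible. Use the corrector for $M_0$ and the stopping time $\sigma$ of Lemma 6.3. It is truncated at $TN^2$, since $NM_0^{1.004}\gg N^2$. Define

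$$\mathcal U^N(t,y)=U_{s}(Ny-\varepsilon vs),\qquad s=N^2t\wedge\sigma.$$

### 7.1 Tightness

By Proposition 6.1 and Lemma 6.3, $U_t=G_t*U_0+\mathcal N_t+o(1)$ uniformly for $t\le\sigma$, with high probability. In the moving frame, the first term converges uniformly to the heat flow of the initial profile.

For $t'\le t$, write $G_{t-s}=G_{t-t'}*G_{t'-s}$ and use Jensen's inequality and (6.1). This bounds the bracket associated with $\mathcal N_t(x)-\mathcal N_{t'}(x')$ by

$$C\varepsilon^2\big(\sqrt{1+t-t'}+|x-x'+\varepsilon v(t-t')|\big).$$

The jumps are $O(\varepsilon)$. Hence, in the macroscopic moving coordinates, every $L^q$ norm of an increment of $\mathcal N$ is at most $C_q(|\delta t|^{1/4}+|\delta y|^{1/2}+\varepsilon)$.

Kolmogorov's criterion gives tightness of the interpolation of $\mathcal N$ from the grid $N^{-2}\mathbb Z\times N^{-1}\mathbb Z$. With high probability, $U$ varies by at most $C\varepsilon\log^2N$ in each grid cell before $\sigma$. Thus $\mathcal U^N$ is tight and its limit points are continuous.

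### 7.2 The martingale problem

Let $\varphi$ be a trigonometric polynomial and put $\varphi_t(x)=\varphi((x+\varepsilon vt)/N)$. Then $(\partial_t+\mathfrak L^*)\varphi_t=N^{-2}(D\varphi''+o(1))$, with $\varphi''$ evaluated at the same point. Test (2.4) against $N^{-1}\varphi_t$. Up to time $\sigma$, the three error terms contribute $O(M_0^{-0.005})$, $O(\mu)$ and $O(\varepsilon)$. So

$$\langle\mathcal U^N_t,\varphi\rangle-\langle\mathcal U^N_0,\varphi\rangle-D\int_0^{t\wedge\sigma/N^2}\langle\mathcal U^N_s,\varphi''\rangle\,ds$$

is a martingale up to $o(1)$, where $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\mathbb T)$. By (2.5), the bracket of this martingale is

$$N^{-2}\int_0^{N^2t\wedge\sigma}\frac1N\sum_x\varphi_s(x)^2Z_s(x)^2\,\tau_xf(\eta_s)\,ds+o(1),\qquad f=\sum_zz^2p(z)(\eta_0-\eta_z)^2.\tag{7.1}$$

We claim that $f$ may be replaced by its mean $2D\rho_N(1-\rho_N)$. Let $f_0$ be $f$ minus this mean, put $\ell=N^{0.05}$, and write $f_0=P_{\ell^2}f_0-S\mathcal G_\ell f_0$. By Lemma 3.2, the first term is $o(1)$ on $\Omega_{M_0}$. For the second, consider

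$$W_s=\frac1N\sum_x\varphi_s(x)^2Z_s(x)^2\,\tau_x\mathcal G_\ell f_0.$$

We have $|W|+\sum_m|\nabla_mW|\le C\ell^2$ and

$$(\partial_s+L)W=\frac1N\sum_x\varphi_s(x)^2Z_s(x)^2\,\tau_xS\mathcal G_\ell f_0+O(\varepsilon\ell^2).$$

By Dynkin's formula, the second term contributes $O(\ell^2/N+\varepsilon\ell^2)$ to (7.1) in $L^2$. This proves the claim.

### 7.3 Identification of the limit

Let $(\mathcal U,\sigma_\infty)$ be a limit point of $(\mathcal U^N,\sigma/N^2)$, and let $\theta$ now denote $\lambda/D$. The martingales above are uniformly bounded. So, up to time $\sigma_\infty$, the process $\mathcal U$ solves the martingale problem for

$$\partial_t\mathcal U=D\partial_x^2\mathcal U+\sqrt{2D\chi}\,(1+\theta\,\mathcal U)\dot W.\tag{7.2}$$

A solution of this martingale problem can be represented with a white noise [KS88], and (7.2) has pathwise unique solutions because its coefficient is Lipschitz [Wal86]. Both facts apply also to stopped solutions. The solution of (7.2) is $(e^{\theta h_{\rm CH}}-1)/\theta$, where $h_{\rm CH}$ is the Cole–Hopf solution of (1.1).

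By Lemma 6.3(1), on the event $\{\sigma_\infty<T\}$ the limiting height reaches the level $\mathfrak m$ in supremum norm at time $\sigma_\infty$. Stop the limiting height when its norm first reaches $\mathfrak m-1$. By uniqueness, it then has the law of $h_{\rm CH}$ stopped in the same way. In particular,

$$\mathbb P(\sigma_\infty<T)\le\mathbb P\Big(\sup_{t\le T}\|h_{\rm CH}(t)\|_\infty\ge\mathfrak m-1\Big).$$

Since $h_{\rm CH}$ is continuous, the right side tends to zero as $\mathfrak m\to\infty$. As $T$ is arbitrary, Theorem 1.1 follows. □

**Remark 7.1** We justify Remark 1.3. Define $y$ by $e^y=1+\gamma\varepsilon/D$, and use the exponent $\theta=-y/\varepsilon$, which converges to $\lambda/D$. Gärtner's computation gives the exact identity

$$LZ(x)=De^{(1-\rho_N)y}Z(x+1)+De^{\rho_Ny}Z(x-1)-D(1+e^y)Z(x).$$

This is (2.4) with $\Psi=\mathcal R=e_1=0$ and

$$c=\frac{D(e^{\rho_Ny}-1)(e^{(1-\rho_N)y}-1)}{\varepsilon y},\qquad v=\frac{D(e^{(1-\rho_N)y}-e^{\rho_Ny})}{\varepsilon}.$$

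Sections 6 and 7 apply with these constants. Expanding in $y$ gives the values in Remark 1.3 up to $o(1)$.
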